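\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,amsthm}
\newcommand\bC{{\mathbb C}}
\newcommand\bR{{\mathbb R}}
\newcommand\bZ{{\mathbb Z}}
\newcommand\bQ{{\mathbb Q}}
\newcommand\bH{{\mathbb H}}
\newcommand\CA{{\mathcal A}}
\newcommand\CB{{\mathcal B}}
\newcommand\CF{{\mathcal F}}
\newcommand\st[1]{\langle #1\rangle}
\newcommand\hf{\tfrac12}
\newcommand\Sym{\operatorname{Sym}}
\newcommand\End{\operatorname{End}}
\newtheorem*{theorem}{Theorem}
\newtheorem*{proposition}{Proposition}
\newtheorem*{lemma}{Lemma}
\newtheorem*{corollary}{Corollary}
\newtheorem*{definition}{Definition}
\numberwithin{equation}{subsection}

\begin{document}
\title{UNITARY SPHERICAL SPECTRUM FOR ARBITRARY CLASSICAL $p$-ADIC GROUPS}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

We determine the spherical unitary dual of the graded Hecke algebra of type $B_n$, for every rank $n$ and every real value of its parameter $c$. This yields the spherical unitary dual of all orthogonal, symplectic, unitary and quaternionic groups over a $p$-adic field, whether or not they are split. The split groups, classified by Barbasch \cite{B}, correspond to $c=0,\frac12,1$. For a general classical group, $c$ can be any of $0,\frac14,\frac12,\dots,\frac74,2$. As in \cite{B} we treat real infinitesimal character, to which the general case reduces.

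The spherical modules $L(\nu)$ are indexed by $\nu\in\bR^n$ up to signed permutations. We arrange the coordinates of $\nu$ into strings in two ways, and obtain two diagrams $D_e(\nu)$ and $D_o(\nu)$. Theorem \ref{3.1} says that $L(\nu)$ is unitary exactly when both diagrams pass one explicit test. It also says that the \textit{relevant} $W$-types of \cite{B} detect unitarity for every $c$. The test takes the place of the description in \cite{B} by centralizers of nilpotent orbits. For general $c$ there is no dual group, the complementary series can be arbitrarily long, and strings of different lengths interact.

\medskip
The split $p$-adic case was also obtained by Mui\'c and Tadi\'c \cite{MT}. Its generic part goes back to \cite{BM}; see \cite{C3} for a recent treatment. The transfer of unitarity from nonsplit groups to Hecke algebras is due to Barbasch and Ciubotaru \cite{BC2}, and settles the groups whose graded algebra is that of a split group. Irreducible principal series with unequal parameters have been studied by the same authors (see \cite{C2}), and we claim nothing new for them. The exceptional algebras coming from $p$-adic groups are treated in \cite{BC1,C1,C2}. Type $B/C$ is the only infinite family which admits unequal parameters.

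More recent work covers nonspherical representations too, but restricts the rank or the exponents. Corank at most $3$ is done in \cite{T}, and corank $4$ in \cite{LLW}. Good parity is done in \cite{AM,CZ}, and purely bad parity in \cite{Lo}. We know of no earlier classification of the spherical unitary dual, for all $n$ and $\nu$, at any $c$ other than Barbasch's three values.

\medskip
From \cite{B} we take the relevant $W$-types, the two induced modules $X_e$ and $X_o$, and the method of deforming strings until they can be removed. The arguments of \cite{B} also use the Kazhdan--Lusztig classification. In its place we use an action of Sklyanin's reflection algebra \cite{S} on the relevant isotypic components, through a Drinfeld functor as in \cite{CGM}. There $c$ is just one more coordinate of a highest weight. It can be deformed, and exchanged with the end of a string. So the induction runs over all real $c$ at once, even if only one value is wanted.

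The main theorem of \cite{B} also covers split real groups. We do not classify the spherical unitary dual of the nonsplit real groups. For $U(p,q)$ and $O(p,q)$ our conditions are necessary, but in general they are not sufficient (section \ref{3.3}).

\medskip
Section 2 sets up the diagrams, and section 3 states the results. Sections 4 and 5 contain the calculations with intertwining operators and the reflection algebra. Necessity is proved in section 6, and sufficiency in section 7.

\section{Description of the spherical parameters}

\subsection{The Hecke algebra}\label{2.1}
Let $W$ be the group of signed permutations of $n$ letters, with simple reflections $s_1,\dots,s_n$ and long element $w_0=-1$. For $c\in\bR$, the algebra $\bH=\bH(n,c)$ is generated by $W$ and commuting elements $x_1,\dots,x_n$. Each $s_i$ commutes with the $x_j$ which it fixes, and
\[
s_ix_i-x_{i+1}s_i=1\quad(i<n),\qquad s_nx_n+x_ns_n=2c .
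\]
Thus the roots $e_i\pm e_j$ have parameter $k_\alpha=1$, and the roots $e_i$ have $k_\alpha=c$. Unitarity refers to the operation $w^*=w^{-1}$, $x_i^*=w_0x_iw_0$. Throughout we write
\[
\gamma:=c-\hf .
\]

For $\nu\in\bR^n$, let $L(\nu)$ be the irreducible module with central character $W\nu$ and a nonzero $W$-fixed vector. It is hermitian, and we normalize its form to be positive on that vector. The spherical matrix coefficient is polynomial in $(\nu,c)$, so unitarity is a closed condition on $(\nu,c)$.

\subsection{Strings and diagrams}\label{2.2}
Let $z,z'\in\bR$ be such that $a=z+z'$ is a positive integer. The \textit{string} with \textit{ends} $z,z'$ and \textit{length} $a$ is the sequence of coordinates
\[
\sigma=\st{z,z'}:=(z-\hf,\ z-\tfrac32,\ \dots,\ \hf-z').
\]
Changing all signs gives $\sigma^\vee=\st{z',z}$. We distinguish $\sigma$ from $\sigma^\vee$ only when we form modules. The lower and upper ends are written
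\[
y=a/2-t,\qquad r=a/2+t,\qquad t\ge0 .
\]

A \textit{diagram} $D=(\sigma_1,\dots,\sigma_m;\beta)$ is a multiset of strings together with a \textit{boundary} $\beta\in\bR\cup\{\infty\}$. A finite boundary counts as an end of $D$, belonging to a string of infinite length.

\begin{definition}
Two ends $z,v$ of different strings, of lengths $a,b$, form a {\rm wall} if
\[
z+v\in\bZ,\qquad 0\le z+v<\min(a,b).
\]
A diagram without walls is {\rm reduced}.
\end{definition}

Any diagram can be reduced by the following steps. At a wall $z,v$, replace $\st{z,z'},\st{v,v'}$ by $\st{z,v},\st{z',v'}$. If $v$ is the boundary, replace $\st{z,z'}$ by $\st{z,v}$, and make $z'$ the boundary. Strings of length $0$ are dropped. The first kind of step preserves the total length and increases the sum of the squares of the lengths. The second kind decreases the total length. So the process stops.

Reduction preserves the multiset of ends, up to cancelling pairs $z,-z$. A reduced diagram has no such pair. The next section shows that it is determined by its ends. We define $D_e(\nu)$ and $D_o(\nu)$ to be the reductions of
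\begin{equation}\label{eq:start}
\big(\st{\hf+\nu_1,\hf-\nu_1},\dots,\st{\hf+\nu_n,\hf-\nu_n};\ \beta\big)
\end{equation}
for $\beta=\gamma$ and $\beta=\infty$ respectively.

\subsection{Relation between the two diagrams}\label{2.3}
A \textit{chain} is a sequence $q=(q_0,\dots,q_N)$, $N\ge0$, such that the sums $a_j=q_j+q_{j+1}$ are strictly increasing positive integers. In particular $q_{j+2}-q_j$ is a positive integer. Put $\tau_j=\st{q_j,q_{j+1}}$.

\begin{lemma}
A reduced diagram is determined by its ends. For every $\nu$ there are a multiset $F$ of strings and a chain with $q_0=(-1)^N\gamma$ such that
\begin{equation}\label{eq:pair}
D_e(\nu)=(F,\tau_{N-2},\tau_{N-4},\dots;\ q_N),\qquad
D_o(\nu)=(F,\tau_{N-1},\tau_{N-3},\dots;\ \infty).
\end{equation}
\end{lemma}

\begin{proof}
Take two reduced diagrams with no common string, and let $\st{z,z'}$ be a shortest string occurring in either. The other diagram cannot have both $z$ and $z'$ among its ends. Indeed, they would lie in different strings of length at least $z+z'$. As there is no wall, one of these would have length $z+z'$, and so would equal $\st{z,z'}$. Deleting common strings, we get the first claim.

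Now delete from $D_e(\nu)$ and $D_o(\nu)$ their common part $F$. One of the two has exactly one end more than the other. This end $q_0$ is $\gamma$ in $D_e$, or $-\gamma$ in $D_o$. If any strings are left, a shortest one must use the extra end, so it is $\tau_0=\st{q_0,q_1}$. Delete it. The other diagram now has an extra end $q_1$, and we continue. The last extra end is the boundary of $D_e$. The lengths increase weakly, and $a_j=a_{j+1}$ would make $\tau_j=\tau_{j+1}$ a common string.
\end{proof}

The ends of a set of strings, up to cancellation, determine its coordinates up to $W$. This is because
\[
\prod_z\frac{u+z}{u-z}=\frac{f(u+\hf)}{f(u-\hf)},\qquad f(u)=\prod_i(u^2-\nu_i^2).
\]
So for any chain with $q_0=(-1)^N\gamma$, the two lists
\begin{equation}\label{eq:core}
\tau_{N-1},\tau_{N-3},\dots\qquad\text{and}\qquad \tau_{N-2},\tau_{N-4},\dots,\st{q_N,-\gamma}
\end{equation}
give the same parameter. We write $L_q$ for its spherical module. Note that $\st{q_N,-\gamma}=(c+k-1,\dots,c)$, with $k=q_N-\gamma\ge0$, is the parameter of the trivial module $\mathbf 1_k$ of $\bH(k,c)$.

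\section{The Main Result}

\subsection{}\label{3.1}
Put $\bar\beta=\max(\beta,-1-\beta)$ and $\bar\infty=\infty$. A string is \textit{inner} for $\beta$ if $r<\bar\beta+1$, and \textit{outer} otherwise. The equality $r=\bar\beta+1$ gives a wall. For finite $\beta$, let $w_a\in[0,\hf]$ be the distance from $a/2+\beta$ to $\bZ$.

\begin{definition}
A reduced diagram with boundary $\beta$ is {\rm admissible} if the following conditions hold.
\begin{description}
\item[(A)] Every outer string of length $a$ has $t<1-w_a$. For each $a$, the number of outer strings of length $a$ with $t>w_a$ is even. When these are listed by increasing $|t-\hf|$, the second, fourth, \dots\ have $t<\hf$.
\item[(B)] If there are inner strings, let $h$ be a longest one among those with the largest upper end. Then the other inner strings, with the lower end $y_h$ as boundary, form an admissible diagram.
\end{description}
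\end{definition}

The diagram in (B) has fewer strings, and it is reduced. Indeed, a new wall $z,y_h$ would need $z\ge r_h$, with $z$ in a string longer than $h$.

Following \cite{B}, the $W$-types with bipartitions $(n-k)\times(k)$ and $(n-k,k)\times(0)$ are called \textit{relevant}.

\begin{theorem}
Let $c\in\bR$ and $\nu\in\bR^n$. The following are equivalent.
\begin{enumerate}
\item The $\bH(n,c)$-module $L(\nu)$ is unitary.
\item The form on $L(\nu)$ is positive on all relevant $W$-types.
\item The diagrams $D_e(\nu)$ and $D_o(\nu)$ are admissible.
\end{enumerate}
\end{theorem}

\subsection*{Examples}
(1) Let $n=2$, $c>1$ and $0\le\nu_2\le\nu_1$, and suppose \eqref{eq:start} is reduced. Condition (A) forces $\nu_1<c$. The boundary in (B) is $\hf-\nu_1$, and the second string must be inner for it. So $L(\nu)$ is unitary exactly when $\nu_1<c$ and $\nu_2<|1-\nu_1|$.

(2) Let $\nu=(c+m,c+m-1,\dots,c-k)$, with integers $m\ge0$ and $0\le k\le c$. Then $D_o$ is a single string, and $D_e=(\st{\gamma,k-\gamma};\gamma+m+1)$ has no outer string. So $L(\nu)$ is unitary.

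\subsection{$p$-adic groups}\label{3.2}
Let $G$ be the identity component of the isometry group of a nondegenerate hermitian or skew-hermitian form over $E$. Here $E$ is a $p$-adic field, a quadratic extension of it, or its quaternion division algebra. Let $n$ be the Witt index, and $m$ the dimension over $E$ of the anisotropic kernel. Put $c=m/2+\kappa$, with $\kappa$ as follows.
\[
\begin{array}{l|c|c}
\text{form}&\kappa&m\\ \hline
\text{orthogonal}&0&0,\dots,4\\
\text{symplectic}&1&0\\
\text{unitary}&1/2&0,1,2\\
\text{quaternionic hermitian}&3/4&0,1\\
\text{quaternionic skew-hermitian}&1/4&0,\dots,3
\end{array}
\]
We assume $c>0$. This leaves out only the split group $SO(2n)$, which is in \cite{B}. A minimal Levi subgroup is $(E^\times)^n\times G_0$ with $G_0$ compact. Its real unramified characters are $\chi_\nu=\prod|\cdot|_E^{\nu_i}$, where $|\cdot|_E$ is the module of $E$.

\begin{corollary}
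Let $K\subset G$ be a special maximal compact subgroup. The $K$-spherical subquotient of the principal series of $\chi_\nu$ is unitary if and only if $D_e(\nu)$ and $D_o(\nu)$ are admissible.
\end{corollary}

\begin{proof}
By \cite[\S\S1--2]{BC2}, for any connected reductive $p$-adic group, unitarity is preserved in both directions on passing to the Iwahori--Hecke algebra, and then to its graded version. For real $\chi_\nu$ the graded algebra has Weyl group $W$, and the $K$-spherical representation goes to $L(\nu)$. The parameter is read off from the trivial representation, for which $\chi_\nu$ is the square root of the modulus character. This has $\nu=(c+n-1,\dots,c)$.
\end{proof}

For a character which is not real, the reduction in \cite{BC2} leads to the graded algebra of a centralizer. Its factors of type $B$ can have other parameters, of either sign. The theorem covers all of them.

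\subsection{Real groups}\label{3.3}
The functors of Ciubotaru and Trapa \cite{CT} take unitary spherical representations of $U(p,q)$ and $O(p,q)$, $p\ge q$, to unitary spherical modules of $\bH(q,c)$. Here $c=(p-q+1)/2$ and $c=(p-q)/2$ respectively. So condition (3) is necessary for these groups.

It is not sufficient in general. For $U(p,2)$ with $p\ge5$, the region $\nu_2+1<\nu_1<c$ of example (1) is cut by the reducibility line $\nu_1+\nu_2=2$. The signature for the real group changes across this line; compare \cite{KS}.

\section{Intertwining operators}

\subsection{}\label{4.1}
We recall standard facts from \cite{BM} and \cite[\S\S5--6]{B}. A string $\sigma$ of length $a$ defines a character of the graded Hecke algebra of $S_a$. The group acts trivially, and $x_i$ acts by the $i$-th coordinate. Write $\sigma\times\tau$ for induction in type $A$. Write $\sigma\rtimes M$ for the module induced from $\sigma$ and an $\bH(m,c)$-module $M$.

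Products of the rank one operators $r_\alpha=(k_\alpha+\alpha(\nu)s_\alpha)/(k_\alpha+\alpha(\nu))$ give
\[
R_{\sigma,\tau}:\sigma\times\tau\to\tau\times\sigma,\qquad
K_{\sigma,M}:\sigma\rtimes M\to\sigma^\vee\rtimes M .
\]
These operators are rational in the positions of the strings, and natural in $M$. They satisfy
\begin{equation}\label{eq:cocycle}
R_{\tau,\sigma}R_{\sigma,\tau}=1,\qquad K_{\sigma^\vee,M}K_{\sigma,M}=1,\qquad
K_{\sigma,\tau\rtimes M}=R_{\tau,\sigma^\vee}K_{\sigma,M}R_{\sigma,\tau}.
\end{equation}
If $M$ has a nondegenerate invariant form, the hermitian dual of $\sigma\rtimes M$ is $\sigma^\vee\rtimes M$. Then $K_{\sigma,M}$ defines an invariant hermitian form wherever it is regular.

\subsection{Maximal Levi components}\label{4.2}
Let $\sigma=\st{z,z'}$ and $\tau=\st{v,v'}$ have lengths $a$ and $b$. The module $\sigma\times\tau$ is the sum of the types $(a+b-p,p)$, $p\le\min(a,b)$. The module $\sigma\rtimes\mathbf 1_0$ is the sum of the types $(a-p)\times(p)$, $p\le a$. On the $p$-th type,
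\begin{equation}\label{eq:scalars}
R_{\sigma,\tau}=\prod_{0\le k<p}\frac{z'+v-k}{z+v'-k},\qquad
K_{\sigma,\mathbf 1_0}=\prod_{0\le k<p}\frac{z'+\gamma-k}{z+\gamma-k}.
\end{equation}
In the first formula, source and target are identified by a constant map, which is the identity if $a=b$. This formula is in \cite[\S6]{B}. So is the second for $c=0,\hf,1$; we check it for all $c$ in section \ref{5.2}. In particular, if $\sigma$ and $\tau$ form no wall, then $R$ is regular and invertible for all orientations of the two strings.

\section{Relevant $W$-types and the reflection equation}

\subsection{$S$-modules}\label{5.1}
Let $V=\bC^2$ have orthonormal basis $v_0,v_1$, and let $\epsilon=\operatorname{diag}(1,-1)$. For a $\mathfrak{gl}_2$-module $U$, put $P=\sum E_{ij}\otimes E_{ji}$ on $V\otimes U$. An \textit{$S$-module} is a finite dimensional space $M$ with a polynomial $S(u)=\sum E_{ij}\otimes S_{ij}(u)$ in $\End(V\otimes M)$ such that, on $V\otimes V\otimes M$,
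\[
(u-v+P)S_1(u)(u+v+P)S_2(v)=S_2(v)(u+v+P)S_1(u)(u-v+P).
\]
We identify two structures which differ by a scalar rational function of $u$. A hermitian form on $M$ is \textit{invariant} if $S(u)$ is self-adjoint for real $u$. The module is \textit{unitary} if it has a positive definite invariant form.

The one dimensional modules $\bC_\beta$ and $\bC_\infty$ have $S=\beta+\hf+u\epsilon$ and $S=1$. For a string $\sigma=\st{z,z'}$ of length $a$, let $\sigma\otimes M$ be the space $\Sym^aV\otimes M$ with
\begin{equation}\label{eq:dress}
S(u)=(u+\hf-z'+P)\,S_M(u)\,(u+\hf-z+P).
\end{equation}
Up to a scalar this is $T(u)S_M(u)T(-u)^{-1}$, where $T$ is an evaluation module of the Yangian of $\mathfrak{gl}_2$. So it is an $S$-module \cite{S}. For a diagram $D$, put
\[
X(D)=\sigma_1\otimes\dots\otimes\sigma_m\otimes\bC_\beta .
\]

The \textit{top vector} of $X(D)$ is the product of the vectors $v_0^a$. It is killed by $S_{10}$. By induction on $m$, the operators $S_{00}(u)$ and $(1+2u)S_{11}(u)-S_{00}(u)$ act on it by $\lambda(u)$ and $2u\lambda(-1-u)$, where
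\[
\lambda(u)=\prod_{z\text{ an end of }D}(u+\hf+z).
\]
These eigenvalues determine the matrix coefficient of the top vector, and hence the irreducible subquotient containing it \cite{S,MR}. A pair of ends $z,-z$ multiplies both eigenvalues by the same scalar. So this subquotient is unchanged by reduction.

\subsection{The Drinfeld functors}\label{5.2}
Let $W$ act on $V^{\otimes n}$, with $S_n$ permuting the factors. Let $s_n$ act on the last factor by $\epsilon$ (case $e$) or trivially (case $o$). The constituents are the types $(n-k)\times(k)$ in case $e$, and $(n-k,k)\times(0)$ in case $o$. In either case put $\CF(M)=V^{\otimes n}\otimes_WM$.

For the principal series $I(\nu)=\bH\otimes_{\bC[x]}\bC_\nu$ we have $\CF(I(\nu))=V^{\otimes n}$. Identify this with $X(D)$, where $D$ is \eqref{eq:start}. Then $S(u)/\lambda(u)$ is the operator on $V^{\otimes(n+1)}$ induced by $K_{(u),I(\nu)}$. By the braid relations, it commutes with the $r_\alpha$.

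\begin{lemma}[compare \cite{CGM}]
Every $\CF(M)$ is naturally an $S$-module. An invariant form on $M$ induces an invariant form on $\CF(M)$.
\end{lemma}

\begin{proof}
Being polynomial in $\nu$, the operator $S(u)$ acts on $V\otimes\CF(\bH)$, a free right $\bC[x]$-module. It commutes with right multiplication by the $x_i$ and by the numerators of the $r_\alpha$, hence by all of $\bH$. So it is left multiplication by an element of $e(\End V^{\otimes(n+1)}\otimes\bH)e$, where $e$ is the average over $W$. This element acts on every $V\otimes\CF(M)$.

It remains to see that the element is fixed by $*$, and this can be checked on $I(\nu)$ for generic real $\nu$. There the form is given by the long intertwining operator, which maps $\CF(I(\nu))$ to $\CF(I(-\nu))$. By \eqref{eq:dress}, the latter is the transpose of the former.
\end{proof}

Passing to symmetric quotients gives $\CF(\sigma\rtimes M)=\sigma\otimes\CF(M)$. So $R$ and $K$ give maps between the modules $X(D)$. The type $(a+b-p,p)$ corresponds to $\Sym^{a+b-2p}V\subset\Sym^aV\otimes\Sym^bV$.

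Put $f_p=E_{10}^pv_0^a\in\Sym^aV$. On $\sigma\otimes\bC_\gamma$, formula \eqref{eq:dress} gives
\[
S_{01}(u)f_p=2u(z+\gamma-p)f_{p+1}.
\]
Since $K$ commutes with $S_{01}$, the second formula in \eqref{eq:scalars} follows.

\subsection{Irreducibility}\label{5.3}
Criteria of the following kind are due to Molev \cite{M}. We include a proof.

\begin{proposition}
If $D$ is reduced, then $X(D)$ is irreducible, for any order and orientation of the strings. It has a unique invariant form equal to $1$ on the top vector, and this form is nondegenerate.
\end{proposition}

\begin{proof}
By section \ref{5.1} and equality of dimensions, it is enough to treat one order. Let the lengths increase from $\sigma_1$ to $\sigma_m$. Write $X(D)=\sigma\otimes M$ with $\sigma=\st{z,z'}$. By induction, $M$ is generated by its top vector $m_0$. Let $Y$ be the submodule generated by $f_0\otimes m_0$.

At $u=z-p-\hf$, the right hand factor of \eqref{eq:dress} sends $v_1\otimes f_p$ to $v_0\otimes f_{p+1}$. Therefore, at this value of $u$,
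\[
\frac{S_{01}(u)}{2u}(f_p\otimes m_0)=\prod_{v}(z+v-p)\ f_{p+1}\otimes m_0 ,
\]
where $v$ runs over the ends for $M$. Since $S(0)$ is a scalar, $S_{01}(u)/u$ is a polynomial, so the formula holds even if $u=0$. For $0\le p<a$ the product is nonzero, because $D$ is reduced and $\sigma$ is shortest. Thus $m_0$ belongs to
\[
M'=\{m\in M:\ \Sym^aV\otimes m\subset Y\}.
\]

Let $m\in M'$. For large $u$ the right hand factor of \eqref{eq:dress} is invertible. Writing $T(u)$ for the left hand factor, we get
\[
\sum_iT_{ki}(u)f\otimes S_{M,ij}(u)m\in Y\qquad\text{for all }f,k,j .
\]
The partial transpose of $T(u)$ is also invertible for large $u$. So $S_{M,ij}(u)m\in M'$. Hence $M'=M$ and $Y=X(D)$.

The transpose of $X(D)$ is obtained by reversing every string, so it too is generated by its top vector. The second highest coefficient of $S_{00}(u)$ is a constant plus $2\sum E_{00}$. So every submodule is a sum of weight spaces. A proper submodule is then killed by the top covector, and must be zero. Finally, $X(D)$ is isomorphic to its transpose, because they have the same $\lambda$. This gives the form.
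\end{proof}

Call a reduced diagram \textit{positive} if this form is positive definite. Call any diagram positive if its reduction is. The form depends continuously on $D$. So positivity is constant along paths of reduced diagrams. The boundary may pass through $\infty$ along such a path, as one sees by dividing $S$ by $\beta+\hf$.

\begin{corollary}
Condition (2) of theorem \ref{3.1} implies that $D_e(\nu)$ and $D_o(\nu)$ are positive.
\end{corollary}

\begin{proof}
In both cases $\CF(L(\nu))$ is a unitary subquotient of $\CF(I(\nu))$ containing the top vector.
\end{proof}

\subsection{}\label{5.4}
\begin{lemma}\ 
\begin{enumerate}
\item Replacing $\beta$ by $-1-\beta$ preserves reducedness and positivity.
\item A positive diagram stays positive if we add a string with $t=0$, or two equal strings with $t<\hf$. Conversely, suppose a reduced positive diagram contains a string with $t=0$, or two equal strings. Then $t<\hf$, and deleting the string, or the pair, leaves a positive diagram.
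\item A limit of positive diagrams is positive.
\item In a reduced positive diagram with finite boundary, the strings have an even number of coordinates of absolute value greater than $|\beta+\hf|$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) We have $z+\beta=k$ if and only if $z'-1-\beta=a-1-k$. Interchanging $v_0$ and $v_1$ preserves $P$, and turns $\bC_\beta$ into $\bC_{-1-\beta}$.

(2) If $t=0$, the product of the standard form on $\Sym^aV$ and an invariant form on $M$ is invariant on $\sigma\otimes M$. On $\sigma\otimes\sigma^\vee\otimes M$, take instead the product with the form given by $R_{\sigma,\sigma^\vee}$. Its eigenvalues are $\prod_{k<p}(2z'-k)/(2z-k)$, $p\le a$. They are all positive exactly when $t<\hf$. For the converse, use the uniqueness in proposition \ref{5.3}.

(3) A diagram is positive exactly when the matrix coefficient of the top vector is a positive functional. This functional is polynomial in the ends.

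(4) A coordinate $\pm(\beta+\hf)$ would give a wall, so we may put the strings in general position. The form is then given by the product of $R$'s and $K$'s which reverses all strings. Evaluate it on the product of the vectors $v_1^a$. Each $R$ contributes $1$. By \eqref{eq:scalars}, the value is $\prod_i(\beta+\hf-\nu_i)/(\beta+\hf+\nu_i)$.
\end{proof}

\section{Necessary conditions for unitarity}

We show that a reduced diagram is positive if and only if it is admissible. With corollary \ref{5.3}, this gives (2)$\Rightarrow$(3) in theorem \ref{3.1}.

\subsection{Moves}\label{6.1}
A \textit{move} consists of decreasing $t$ for one string, through reduced diagrams, until either $t=0$ or the string equals another one with $t<\hf$. The string, or the pair, is then deleted. By lemma \ref{5.4}(2), the diagram is positive before a move if and only if it is positive after it.

During a move, the ends of the moving string stay between their initial values. We will often use two immediate consequences of the definitions.
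\begin{description}
\item[(W1)] A string which is inner for $\beta$ forms no wall with an end equal to $\beta$.
\item[(W2)] An end $z>r_\tau-1$ forms no wall with the string $\tau$.
\end{description}

\begin{lemma}
Let $D$ be reduced. Suppose it has outer strings, and that they all satisfy the inequality $t<1-w_a$ of {\rm(A)}. Then they all have $y>\bar\beta$ and $t\ne w_a$. Let $a$ be the largest of their lengths, $w=w_a$ and $p=a/2+w$. Then $p\ge\bar\beta+1$, and every string which is inner, or not of length $a$, has $r<p$. Moreover:
\begin{enumerate}
\item An outer string of length $a$ with $t<w$ can be moved to $t=0$.
\item Suppose at least two strings of length $a$ have $t>w$, and let $t_1,t_2$ be the first two in the order of {\rm(A)}. Then $t_1$ can be deformed to $t_2$ through reduced diagrams. If $t_2<\hf$, this is a move.
\end{enumerate}
In both cases the ends of the deformed string stay greater than $\bar\beta$.
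\end{lemma}

\begin{proof}
We may assume $\beta=\bar\beta$. The inequality $t<1-w_a$ says that $[y,r]$ contains at most one point of $\beta+\bZ$. So $r>\beta+1$ implies $y>\beta$. Then $t=w_a$ would be a wall with the boundary.

Since $a/2>\beta+\hf$, a nearest point of $\beta+\bZ$ to $a/2$ is at least $\beta+1$. Thus $p\ge\beta+1$, and inner strings have $r<p$. We have $w_{a-1}=\hf-w$, so outer strings of length $a-1$ have $r<p$. Shorter ones have $r<a/2$.

Let a string of length $a$ vary in $0\le t<1-w$. Its ends exceed $p-1\ge\beta$. By (W2), it forms no wall with strings of other lengths. The only possible walls are $t=w$, and $t+t'=1$ for another string of length $a$. The path in (1) meets neither.

In (2), the path lies in $(w,1-w)$, so only strings with $t'>w$ matter. These satisfy $|t'-\hf|\ge|t_2-\hf|$, whereas the interior points of the path have $|t-\hf|<|t_2-\hf|$. A wall at the endpoint would already be a wall of $D$. If $t_2<\hf$, then $t_1\ge t_2$.
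\end{proof}

\subsection{}\label{6.2}
\begin{proposition}
An admissible diagram can be emptied by moves, and is therefore positive. If it has outer strings, the first move can be chosen among them, with ends staying greater than $\bar\beta$.
\end{proposition}

\begin{proof}
By (A) and lemma \ref{6.1}, the outer strings can be removed, starting with the longest. By induction, the diagram in (B) can be emptied by moves. These are also moves in $D$. There is no wall with $y_h$, since it was the boundary. There is none with $\beta$ or $r_h$, by (W1). Finally $h$ moves to $t=0$, again by (W1).
\end{proof}

\subsection{}\label{6.3}
For the converse we add auxiliary complementary series, and apply the parity condition \ref{5.4}(4). Call $D$ \textit{generic} if $1$, $\beta$ and the numbers $t$ are linearly independent over $\bQ$.

\begin{lemma}
A reduced positive diagram with finite boundary $\beta>-\hf$ has no string with $-1-\beta<y<\beta$ and $r>\beta+1$.
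\end{lemma}

\begin{proof}
Let $\sigma=\st{r,y}$ be such a string, of length $a$. We may assume $D$ is generic. Write $X(D)=\sigma\otimes M$. Let $b=\lceil 2r-2\rceil$. Since $r-y>1$, we have $b\ge a$. The string $\tau=\st{r-1,x}$ of length $b$ has $t<\hf$. By the proof of \ref{5.4}(2), the module $\tau^\vee\otimes\tau\otimes\sigma\otimes M$ is unitary.

The strings $\tau$ and $\sigma$ are linked. By \cite[\S4]{CP}, their tensor product as Yangian modules has two composition factors. Up to a scalar twist, one of them is obtained by deleting from both strings their common coordinates and the two adjacent ones. Here this leaves the string $\rho=\st{-y-1,x}$, of length $b-a\ge0$. So $\tau^\vee\otimes\rho\otimes M$ is unitary, and its diagram is reduced by genericity.

Counted modulo $2$, the coordinates of $\tau$ and $\rho$ differ from those of $\sigma$ by $r-\hf$ and $-y-\hf$. Exactly one of these exceeds $\beta+\hf$ in absolute value. So one of the two diagrams violates \ref{5.4}(4).
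\end{proof}

\subsection{Raising the boundary}\label{6.4}
\begin{lemma}
Let $D$ be generic and positive, with $\beta>-\hf$. Let $\beta'\in\pm\beta+\bZ$ and $\beta'\ge\beta$. Then there is a reduced positive diagram with boundary $\beta'$, made of the strings of $D$ and at most two further strings which are inner for $\beta'$.
\end{lemma}

\begin{proof}
We may assume $\beta'>\beta$, and then $\beta'>0$. Choose $\beta_0\in\{\beta,-1-\beta\}$ congruent to $\beta'$ modulo $\bZ$. Choose $x\in(\beta',\beta'+1)$ with $x+\beta'\in\bZ$. Give $D$ the boundary $\beta_0$, and add two copies of $\st{x,\beta'}$. The result is positive by \ref{5.4}(1) and (2).

The ends $x,\beta_0$ form a wall. One step of reduction gives the new strings $\st{x,\beta_0}$ and $\st{x,\beta'}$, and the boundary $\beta'$. By genericity no wall is left.
\end{proof}

\subsection{}\label{6.5}
\begin{proposition}
A reduced positive diagram is admissible.
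\end{proposition}

\begin{proof}
We first prove (A), so $\beta$ is finite. If (A) fails for $D$, it fails for some nearby generic diagram, which is still positive. So assume that $D$ is generic and $\beta>-\hf$.

Given an outer string, let $\beta'$ be the largest element of $\beta+\bZ$ below $r-1$. Then $\beta'\ge\beta$. Lemmas \ref{6.3} and \ref{6.4} give $y>\beta'$ or $y<-1-\beta'$. The second alternative would make $y+r<1$. So $[y,r]$ contains just one point of $\beta+\bZ$, that is, $t<1-w_a$.

Let $a,w,p$ be as in lemma \ref{6.1}. Raise the boundary to $p-1$ by lemma \ref{6.4}. Each string of length $a$ with $t>w$ has exactly one coordinate of absolute value greater than $p-\hf$. The other strings have none. By \ref{5.4}(4), the number of the former is even.

If this number is not zero, lemmas \ref{6.1}(2) and \ref{5.4}(2) show that $t_2<\hf$, and that the first two can be removed. Continuing, we remove all outer strings of length $a$, and verify (A) for them. We then pass to the next length.

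Now let $D$ be arbitrary. By (A), its outer strings can be removed by moves. Deform the boundary from $\bar\beta$ up to $\infty$, and then from $-\infty$ up to $-r_h$. By (W1), no wall is met before the endpoint. At the endpoint the boundary cancels $r_h$, and the reduction is the diagram in (B). It is positive by \ref{5.4}(3), and so admissible by induction.
\end{proof}

In particular, admissibility is preserved by moves and by small deformations.

\section{Unitarity}

It remains to prove (3)$\Rightarrow$(1) in theorem \ref{3.1}. Write the diagrams as in \eqref{eq:pair}. Replace $q_j$ by $q_j+(-1)^j\eta$ for a small $\eta$, and change $\gamma=(-1)^Nq_0$ accordingly. Perturb the strings of $F$ as well. Both diagrams stay reduced and admissible. Since unitarity is closed in $(\nu,c)$, we may assume for the rest of the paper that
\[
1,\ \gamma,\ \text{and the }t\text{ of the strings in }F\text{ are linearly independent over }\bQ .
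\]

\subsection{Invertibility of the operators}\label{7.1}
Let $q$ be a chain with $q_0=(-1)^N\gamma$. By \eqref{eq:core}, $L_q$ is a subquotient of both
\[
X_o=\tau_{N-1}\times\tau_{N-3}\times\dots\rtimes\mathbf 1_0,\qquad
X_e=\tau_{N-2}\times\tau_{N-4}\times\dots\rtimes\mathbf 1_k .
\]
Say that a string \textit{avoids} $q$ if it forms no wall with any $\tau_j$, and none with the boundary $q_N$.

\begin{lemma}
If $\sigma$ avoids $q$, then $K_{\sigma,L_q}$ is regular and invertible. If also $t=0$, it is the identity.
\end{lemma}

\begin{proof}
The hypothesis holds for $\sigma^\vee$ too, so invertibility follows from regularity. By naturality, it is enough to prove regularity for one of $X_o$, $X_e$. The factors $R$ in \eqref{eq:cocycle} are regular in both cases. Let $\sigma=\st{z,z'}$.

If $z+\gamma\notin\bZ$, then $K_{\sigma,\mathbf 1_0}$ is regular by \eqref{eq:scalars}, and we use $X_o$. This includes the case $t=0$. There $K_{\sigma,\mathbf 1_0}=1$, and the factors $R$ cancel.

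If $z+\gamma\in\bZ$, then $z-\gamma$ and $2z$ are not integers, and we use $X_e$. The operator $K_{\sigma,\mathbf 1_k}$ comes from a product of the $K_{(x),\mathbf 1_k}$ for the coordinates $x$ of $\sigma$, and of operators $r_\alpha$ with $\alpha(\nu)\in2z+\bZ$. The latter are regular.

The module $(x)\rtimes\mathbf 1_k$ contains only relevant $W$-types. So by section \ref{5.2}, the poles of $K_{(x),\mathbf 1_k}$ are poles of $S(x)/\lambda(x)$ for $\CF(\mathbf 1_k)$. This $S$-module is $\bC_{q_N}$ in case $e$, and $\st{q_N,-\gamma}\otimes\bC_\infty$ in case $o$. A pole therefore needs $x+\hf=-q_N$ or $x+\hf=\gamma$. The first is a wall with the boundary $q_N$. The second contradicts $z-\gamma\notin\bZ$.
\end{proof}

\subsection{Increasing chains}\label{7.2}
These modules play the role of the spherical unipotent representations in \cite{B}.

\begin{proposition}
If $q_0\le q_1\le\dots\le q_N$, then $L_q$ is unitary.
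\end{proposition}

\begin{proof}
We first show that every weight $\mu$ of $L_q$ satisfies $\mu_1+\dots+\mu_j\ge0$ for all $j$.

The weights of an induced module come from the minimal coset representatives. So in either of $X_o$, $X_e$, the entries $\mu_1,\dots,\mu_j$ split into runs
\[
v-\hf,\ v-\tfrac32,\ \dots,\ \hat v+\hf\qquad(\hat v\le v).
\]
There is one run, possibly empty, for each end $v$ of a string, and one for $v=q_N$ in $X_e$. The two ends of a string satisfy $\hat v+\hat v'\ge0$. For the string $\tau_i$ this gives $|\hat v|,|\hat v'|\le q_{i+1}$.

The multiset of the $\hat v$ is obtained from that of the $v$ by adding the $\mu_i-\hf$ and removing the $\mu_i+\hf$, $i\le j$. In one of the two modules the $v$ are $q_1,\dots,q_N$, and in the other they are $q_0,\dots,q_N$. So the two multisets of $\hat v$ have the form $Z$ and $Z\cup\{q_0\}$.

Let $1\le i\le N$. If $i$ is even, the strings $\tau_1,\tau_3,\dots,\tau_{i-1}$ give $i$ elements of $Z$ of absolute value at most $q_i$. If $i$ is odd, the strings $\tau_0,\tau_2,\dots,\tau_{i-1}$ give $i+1$ such elements of $Z\cup\{q_0\}$. So the $i$-th smallest absolute value in $Z$ is at most $q_i$. Hence
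\[
2(\mu_1+\dots+\mu_j)=\sum_{i=1}^Nq_i^2-\sum_{\hat v\in Z}\hat v^2\ge0 .
\]

Thus the Iwahori--Matsumoto dual of $L_q$ is tempered, which implies unitarity. We recall an argument valid for all real $c$, based on the model of Heckman and Opdam \cite{HO}. Let $\varphi\ne0$ be a $W$-invariant functional on $L_q$. Let $C$ be the cone of $\xi=\sum\xi_ix_i$ with $\xi_1\ge\dots\ge\xi_n\ge0$. For $\delta>0$ put
\[
(m,m')_\delta=\sum_{w\in W}\int_C\varphi(e^{-\xi}wm)\,\overline{\varphi(e^{-\xi}wm')}\,e^{-\delta\xi_1}\,d\xi .
\]
This converges by the inequality just proved. It is nonzero, positive semidefinite and $W$-invariant.

The elements $\tilde x=x-\hf\sum_{\alpha>0}k_\alpha\langle x,\check\alpha\rangle s_\alpha$ satisfy $\tilde x^*=-\tilde x$ and $w\tilde xw^{-1}=\widetilde{wx}$. In $(\tilde xm,m')_\delta+(m,\tilde xm')_\delta$, the terms with $s_\alpha$ cancel between $w$ and $s_\alpha w$. Integrate the rest by parts. The boundary terms cancel in the same way, since a simple reflection commutes with the $\xi$ which it fixes. What remains is $O(\delta)\|m\|_\delta\|m'\|_\delta$. Rescale the forms to have norm $1$, and take a limit point as $\delta\to0$. This is a nonzero invariant positive semidefinite form, and it is definite because $L_q$ is irreducible.
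\end{proof}

\subsection{General chains}\label{7.3}
\begin{proposition}
If $q_j<q_{j+1}+1$ for $1\le j<N$, then $L_q$ is unitary.
\end{proposition}

\begin{proof}
Use induction on $N$. By proposition \ref{7.2}, we may assume $q_{j+1}<q_j$ for some $j\ge0$. If $j\ge1$, let $q'$ be $q$ with $q_j,q_{j+1}$ deleted. If $j=0$, let $q'=(-q_0,q_2,\dots,q_N)$. Then $q'$ is a chain for the same $\gamma$, and it satisfies the hypothesis. The parameter of $L_q$ is that of $L_{q'}$ together with $\tau_j$.

Let $\sigma$ have length $a_j$, and ends $z$ strictly between $q_{j+1}$ and $q_j$. We claim that $\sigma$ avoids $q'$. If $j\ge1$, this interval has length less than $1$, so it misses $\pm q_j+\bZ$. If $j=0$, then $z-q_0<0$. Moreover $q_2\ge q_0+1$ and $q_3>q_2-1$, so $q_i>q_0$ for all $i\ge2$. Thus $z+q_i>a_0$, and the claim follows.

By lemma \ref{7.1}, the form on $\sigma\rtimes L_{q'}$ is nondegenerate for all these $\sigma$, and positive definite at $t=0$. So it is always positive definite. Let $\sigma$ tend to $\tau_j$.
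\end{proof}

\subsection{A move in both diagrams}\label{7.4}
In the next lemma, $q$ is any chain with $q_0=\pm\gamma$.

\begin{lemma}
Suppose that
\[
\CA=(F,\tau_{N-2},\tau_{N-4},\dots;q_N),\qquad \CB=(F,\tau_{N-1},\tau_{N-3},\dots;\infty)
\]
are reduced and admissible. If $F$ is empty, then $q_j<q_{j+1}+1$ for $1\le j<N$. Otherwise there is a move among the strings of $F$ during which the moving string avoids $q$.
\end{lemma}

\begin{proof}
Use induction on $N+|F|$. Condition (B) does not involve $\beta$. So if all strings of an admissible diagram are inner, its boundary may be replaced by any other for which they are inner.

For $N=0$, apply proposition \ref{6.2}. For $N=1$ and $F$ nonempty, take any move in $\CA=(F;q_1)$. The moving string can meet a wall with $q_0$ only if $r\ge q_0+1$ and $y\le q_1-1$. If $q_0>q_1$, then $q_0>\bar q_1$. Such a string would be outer, with $y<\bar q_1$, contrary to lemma \ref{6.1}. So for $N=1$ we are done unless
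\begin{equation}\label{eq:None}
q_0<q_1,\quad\text{and some string of $F$ has }r\ge q_0+1 .
\end{equation}

If $N\ge2$, the string $\tau_{N-2}$ has the end $q_{N-2}<q_N$, so it is inner in $\CA$ by lemma \ref{6.1}. Thus $-q_N<q_{N-1}<\bar q_N+1$. In all remaining cases we therefore have
\begin{equation}\label{eq:top}
\bar q_N=q_N,\qquad q_i<q_N+1\quad\text{for all }i .
\end{equation}

Suppose $\CA$ has outer strings. By \eqref{eq:top} they lie in $F$. The move of proposition \ref{6.2} has ends greater than $q_N$, so it avoids $q$ by (W2). From now on, assume all strings of $\CA$ are inner. By (W1), no move can then meet a wall with an end $\ge q_N$.

\smallskip
\textit{Case 1: every string of $F$ has $r<\max q_i$.} Suppose $q_N>q_{N-1}$. Apply (B) to $\CB$; this removes $\tau_{N-1}$ and gives the boundary $q_{N-1}$. Give $\CA$ the boundary $\infty$. We obtain the pair of diagrams for $(q_0,\dots,q_{N-1})$.

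Suppose instead $q_{N-1}>q_N$, so $N\ge2$. Apply (B) to both diagrams. In $\CA$ this removes $\tau_{N-2}$ and gives the boundary $q_{N-2}$. In $\CB$ it removes $\tau_{N-1}$ and gives the boundary $q_N$, which we replace by $\infty$. We obtain the pair for $(q_0,\dots,q_{N-2})$.

In either situation the discarded ends are $\ge q_N$, so a move avoiding the shorter chain avoids $q$. If $F$ is empty, the inequalities follow from the induction hypothesis and \eqref{eq:top}; in the second situation, note also that $q_{N-2}<q_{N-1}$.

\smallskip
\textit{Case 2: the string $h\in F$ with the largest upper end has $r_h>\max q_i$.} Apply (B) to both diagrams. We get admissible diagrams $\CA'$, $\CB'$ with the same boundary $\beta=y_h$. Put
\[
x=\max(r_h-1,\ \bar\beta+1)\in\pm\beta+\bZ .
\]
Suppose $x$ lies between the ends of some $\tau_j$. Then $\tau_j$ is outer for $\beta$, and has $t>w_{a_j}$. It belongs to just one of $\CA'$, $\CB'$, and their other strings of length $a_j$ are the same. This contradicts the parity condition in (A). So all $q_i$ lie on the same side of $x$.

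If they lie above $x$, they are all in $(r_h-1,r_h)$. Then $N=1$ and $r_h<q_0+1$, contrary to \eqref{eq:None}. So they lie below $x$. Since $q_N>r_h-1$, we get $x=\bar\beta+1>r_h-1\ge-\beta$. Hence $\bar\beta=\beta$, and
\begin{equation}\label{eq:below}
q_i<y_h+1\quad\text{for all }i .
\end{equation}

There are three possibilities.
\begin{itemize}
\item $F=\{h\}$. Move $h$ to $t=0$. It avoids $q$ by \eqref{eq:below} and (W2).
\item $\CA'$ has outer strings. By \eqref{eq:below} they lie in $F$. The move of proposition \ref{6.2} has ends greater than $y_h$, so it avoids $q$ by (W2). It meets no wall with $y_h$, which is the boundary, or with $r_h$.
\item All strings of $\CA'$, and hence of $\CB'$, are inner. Restore the boundaries $q_N$ and $\infty$, and apply the induction hypothesis to $F\setminus\{h\}$. By (W1), the resulting move meets no wall with $h$.\qedhere
\end{itemize}
\end{proof}

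\subsection{End of the proof of theorem \ref{3.1}}\label{7.5}
Let $F\rtimes L_q$ be the module induced from the strings of $F$ and $L_q$. It has $L(\nu)$ as a subquotient. By section \ref{4.2} and lemma \ref{7.1}, all the operators $R$ and $K$ for these strings are regular and invertible. So the module does not depend on their order or orientation. We prove that it is unitary, by induction on $|F|$.

If $F$ is empty, use lemma \ref{7.4} and proposition \ref{7.3}. Otherwise, take the move of lemma \ref{7.4}, with moving string $\sigma$. The operators stay regular and invertible along it. Let $F'$ be what is left after the move. Both of its diagrams are admissible, so $M=F'\rtimes L_q$ is unitary.

Suppose $\sigma$ moves to $t=0$. The form on $\sigma\rtimes M$ defined by $K_{\sigma,M}$ is nondegenerate throughout. At $t=0$ we have $K_{\sigma,M}=1$, by lemma \ref{7.1} and \eqref{eq:cocycle}. So the form is positive definite.

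Suppose $\sigma$ moves to a string $\tau$ with $t<\hf$. The form on $\sigma\times\tau\rtimes M$ defined by
\[
K_{\tau,M}\,R_{\tau,\sigma^\vee}\,K_{\sigma,M}\,R_{\sigma,\tau}
\]
is nondegenerate throughout. At $\sigma=\tau$ we have $R_{\tau,\tau}=1$. The form is then the pullback by $K_{\tau,M}$ of the form on $\tau\times\tau^\vee\rtimes M$ defined by $R_{\tau,\tau^\vee}$. The latter is positive definite by \eqref{eq:scalars}.

Thus $F\rtimes L_q$ is unitary in both cases, and so is $L(\nu)$. This proves (3)$\Rightarrow$(1). Since (1)$\Rightarrow$(2) is clear, the theorem follows.\qed

\end{document}
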